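\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{NN}[thm]{}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\K}{{\cal K}}
\newcommand{\js}{{\cal Z}}
\newcommand{\zo}{{\cal Z}_0}
\newcommand{\W}{{\cal W}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Cu}{\operatorname{Cu}}
\newcommand{\CA}{$C^*$-algebra}

\title{Homotopy classification of homomorphisms\\ into $\js$-stable \CA s}
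\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $C$ be a separable nuclear \CA\ and $A$ a $\sigma$-unital $\js$-stable \CA.
We prove that two unitizably full homomorphisms from $C$ to $A$ are homotopic if and only if
they have the same class in $KK(C,A)$. For unital full homomorphisms this holds up to an inner
automorphism. We do not assume simplicity, the UCT, or anything about traces or stable rank,
and we do not stabilize. If $A$ absorbs the stably projectionless algebra $\zo$ and there is one
full homomorphism from $C$ to $A$, then every element of $KK(C,A)$ is the class of one.
As a consequence, two separable simple nuclear stably projectionless $\zo$-stable \CA s are homotopy
equivalent exactly when they are $KK$-equivalent and both or neither have a tracial state.
\end{abstract}

\section{Introduction}

In the purely infinite part of the Elliott program, Kasparov theory has a concrete meaning.
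By the work of Kirchberg and Phillips (see \cite{Ph} and \cite{Ga}), the elements of $KK(C,A)$ are the
homotopy classes of full homomorphisms from $C$ to $A$ when $C$ is separable and nuclear and $A$ is
$\sigma$-unital, stable, ${\cal O}_\infty$-stable and has a full projection. The Universal Coefficient
Theorem (UCT) is needed only afterwards, to compute this group. The stably finite theory has a different form.
There the target absorbs the Jiang--Su algebra $\js$, and maps are classified by $K$-theory, traces and
determinants, usually for a simple target and a domain in the UCT class (see \cite{Lasy} and \cite{CGSTW}).

Our starting point is a paper of H. Lin \cite{Lin}, which prepares the classification of stably
projectionless algebras. For a separable simple $\js$-stable \CA\ $A$, it shows that
$U(\tilde A)/U_0(\tilde A)=K_1(A)$ (Corollary 3.8 there; see also \cite{Ji} and \cite{Hua}).
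When $A$ is stably projectionless and exact with continuous scale, it also constructs homomorphisms from certain
one-dimensional noncommutative CW complexes which approximately realize a given invariant (Corollary 7.4 there).
Both results avoid the hypothesis of stable rank one, which was established later in \cite{FLL}.

A unitary in $1+A$ is the same thing as a homomorphism from $C_0(\R)$ to $A$, and $K_1(A)=KK(C_0(\R),A)$.
So the first result says that, for this one domain, $KK$-theory already decides homotopy inside $A$.
We show that this is true for all separable nuclear domains and all $\sigma$-unital $\js$-stable targets. For
unitizably full homomorphisms $\phi,\psi:C\to A$ (Definition \ref{Dfull}) we prove that
\[
\phi\ \text{is homotopic to}\ \psi\quad\Longleftrightarrow\quad KK(\phi)=KK(\psi)
\]
(Theorem \ref{Tunique}). Neither algebra has to be simple, $A$ need not be exact, and the two maps need
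not agree on traces. The homotopy consists of homomorphisms into $A$ itself.

Traces can prevent a $KK$-class from coming from a homomorphism. We show that no such obstruction remains
when $A$ absorbs the algebra $\zo$ of Gong and Lin \cite{GL}. As soon as there is one full homomorphism from $C$ to
$A$, we obtain a bijection
\[
\{\text{full homomorphisms } C\to A\}/\text{homotopy}\ \cong\ KK(C,A)
\]
(Theorem \ref{Texist}). This leads to a homotopy classification, without the UCT, of the separable simple nuclear
stably projectionless $\zo$-stable \CA s. The complete invariant is the $KK$-type, together with
whether or not there is a tracial state (Theorem \ref{Tclass}).

The closest earlier results that we know go in the other direction. Schafhauser \cite{Srig} shows that
homotopy equivalent unital separable simple nuclear $\js$-stable algebras are isomorphic when
projections separate traces. Castillejos, Debets and Szab\'o \cite{CDS} show that separable simple nuclear
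$\zo$-stable algebras are isomorphic when they are \emph{trace-preservingly} homotopy equivalent.
Theorem \ref{Tclass} says exactly what is left of the latter equivalence when the condition on traces is dropped.

The proofs start from the stable uniqueness theorem of Dadarlat and Eilers \cite{DE} (see also \cite{Lstab}).
It provides a homotopy after infinitely many copies of a full map have been added, and a finite algebra
has no room for these copies. We first slow the homotopy down, so that the $j$-th added copy is in use only
on a very short parameter interval. We then substitute for the parameter a self-adjoint element of $\js$ with diffuse
spectrum. Now the $j$-th copy is needed only on a piece of very small trace, and all these pieces together can be
borrowed from the original maps. Using a tensor factor $\js$ to remove a stabilization goes back to
Jiang \cite{Ji}, and it is combined with the Dadarlat--Eilers theorem in a different way in \cite{CGSTW}.

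Our results do not settle whether the UCT can be removed from the last theorem of \cite{Lin}, nor
whether all nuclear \CA s satisfy it. They avoid the UCT by working with $KK$-theory, and they concern
homotopy rather than isomorphism.

Section 2 collects the known results that we use. Section 3 contains two lemmas which compress
an infinite matrix of maps into a single entry. In Section 4 we construct the homotopy, and in Section 5 we deduce
the uniqueness theorem. The existence theorem and the classification are in Section 6.

\section{Basics}

\begin{NN}
Homomorphisms are $*$-homomorphisms, and $\phi\simeq\psi$ means that $\phi$ and $\psi$ are joined by a
point-norm continuous path of homomorphisms. Tensor products are minimal.
We let $\K$ be the compact operators on $\ell^2(\{0,1,2,\dots\})$, with matrix units $e_{ij}$.
We identify $M_N$ with the span of the $e_{ij}$ with $i,j<N$, and put $M_0=0$.
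For homomorphisms $\phi,\theta:C\to A$ we write
\[
\theta^\infty=1\otimes\theta,\qquad
\phi\oplus\theta^\infty=e_{00}\otimes\phi+(1-e_{00})\otimes\theta .
\]
These are homomorphisms into the multiplier algebra $M(\K\otimes A)$.
By $C^\dagger$ we mean $C$ with a new unit adjoined, and $\theta^\dagger$ is the unital extension of $\theta$.
For a trace $\tau$ and $a\ge0$, put $d_\tau(a)=\lim_n\tau(a^{1/n})$.
\end{NN}

\begin{df}\label{Dfull}
A homomorphism $\theta:C\to A$ is \emph{full} if the induced map $C\to A/I$ is injective for every closed
ideal $I\ne A$. It is \emph{unitizably full} if, in addition, none of these induced maps is unital.
The second condition is automatic if $C$ is not unital, or if $A$ has no nonzero unital quotient.
It implies that $A\theta^\dagger(x)A$ spans a dense subspace of $A$ for every nonzero $x\in C^\dagger$.
\end{df}

\begin{NN}\label{NZ}
The algebra $\js$ contains a positive element $z$ with spectrum $[0,1]$ such that $\tau(f(z))=\int_0^1f$
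for all $f\in C([0,1])$ \cite[Theorem 2.1]{Ro}. We fix $z$. We also fix mutually orthogonal positive
elements $h_0,h_1,\dots\in C^*(z)$ with
\begin{equation}\label{Eh}
d_\tau(h_j)=2^{-j-1}.
\end{equation}
Any two unital homomorphisms from $\js$ to $\js\otimes\js\otimes\js$ are homotopic \cite[Theorem 2.2]{DW}.
Hence, if $A\cong A\otimes\js$, the map $a\mapsto a\otimes1\otimes1$ is homotopic to an isomorphism
$A\to A\otimes\js\otimes\js$. If $A$ is also unital, then $U(A)\to K_1(A)$ is surjective (\cite{Ji}, \cite{Hua}).
\end{NN}

\begin{lem}\label{Lcomp}
Let $R$ be a unital exact $\js$-stable \CA. Let $f,f'\in R$ be positive contractions with $f'f=f$,
and let $b\in R_+$ be full. Suppose that $d_\tau(f')\le\frac12d_\tau(b)$ for every tracial state $\tau$ of $R$.
Then there is $t\in\overline{bR}$ with $t^*t=f$.
\end{lem}

\begin{proof}
The Cuntz semigroup of $R$ is almost unperforated \cite[Theorem 4.5]{Ro}, and $2$-quasitraces on $R$ are
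traces \cite{Ha}. Since $b$ is full, $f'$ is Cuntz subequivalent to $b$ \cite[Proposition 6.2]{ERS}.
So there is $x\in\overline{bR}$ with $x^*x=(f'-\frac12)_+$. Take $t=x(2f)^{1/2}$.
\end{proof}

Recall that a \emph{Cuntz pair} consists of two homomorphisms $\Phi,\Psi:C\to M(\K\otimes B)$ whose difference
takes values in $\K\otimes B$. It has a class $[\Phi,\Psi]\in KK(C,B)$. We use the notion of an \emph{absorbing}
homomorphism in the non-unital sense of \cite{Th}.

\begin{thm}[\cite{Th}, \cite{DE}]\label{TDE}
Let $C$ be separable and $B$ be $\sigma$-unital. Let $\gamma:C\to M(\K\otimes B)$ be an absorbing homomorphism
which is an infinite repeat.
\begin{enumerate}
\item[\rm(a)] For each homomorphism $\sigma:C\to M(\K\otimes B)$ there is a norm-continuous path of unitaries $(w_t)_{t\ge0}$ with
$\|w_t(\gamma\oplus\sigma)(c)w_t^*-\gamma(c)\|\to0$ for all $c\in C$.
\item[\rm(b)] Each element of $KK(C,B)$ has the form $[\Phi,\gamma]$.
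\item[\rm(c)] If $[\Phi,\Psi]=0$, there is a norm-continuous path of unitaries $(u_t)_{t\ge0}$ in
$1+M_2(\K\otimes B)$, with $u_0=1$, such that
$\|u_t(\Phi\oplus\gamma)(c)u_t^*-(\Psi\oplus\gamma)(c)\|\to0$ for all $c\in C$.
\end{enumerate}
\end{thm}

The normalization $u_0=1$ in (c) is explicit in \cite{GS}. It also follows from (a) with $\sigma=0$.
Indeed, the paths $w_t(1\oplus v)w_t^*$ with $v\in 1+\K\otimes B$ unitary commute asymptotically with $\gamma$
and represent all of $K_1(B)$. After multiplying by one of them, $u_0$ can be joined to $1$.

The next lemma is well known.

\begin{lem}\label{Labs}
Let $C$ be separable and nuclear, and let $B$ be $\sigma$-unital. Let $\theta:C\to M(B)$ be a homomorphism such that
$B\theta^\dagger(x)B$ spans a dense subspace of $B$ for each nonzero $x\in C^\dagger$.
Then $\theta^\infty$ is absorbing.
\end{lem}

\begin{proof}
The finite sums $x\mapsto\sum_i b_i^*(e_{00}\otimes\theta^\dagger(x))b_i$ with $b_i\in\K\otimes B$ form an operator
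convex cone. Their values at any nonzero $x$ generate $\K\otimes B$ as an ideal. By \cite[Theorem 4.2]{KR},
they are point-norm dense in the completely positive maps from $C^\dagger$ to $\K\otimes B$.
Such a sum equals $W_n^*(1\otimes\theta^\dagger(\cdot))W_n$ for $W_n=\sum_ie_{n+i,0}b_i$, and
$W_n^*b\to0$ for every $b\in\K\otimes B$. This is the criterion of \cite[Theorem 2.5]{Th}.
\end{proof}

\begin{NN}\label{NZ0}
The algebras $\zo$ and $\W$ are simple, nuclear and stably projectionless. Each has a unique trace up to scaling, and this
trace is bounded. Each is an inductive limit of one-dimensional noncommutative CW complexes with trivial $K_1$-group.
The algebra $\W$ is $KK$-contractible, while $K_0(\zo)=\Z$ and the trace vanishes on $K_0(\zo)$.
Moreover $\zo\cong\zo\otimes\js\cong\zo\otimes\zo$, and $\zo$ embeds in $\W$.
See \cite{GL}, or the summary in \cite[Section 1]{CDS}.
A \CA\ $A$ is \emph{$\zo$-stable} if $A\cong A\otimes\zo$. It is then $\js$-stable and has no nonzero unital quotient.
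\end{NN}

\begin{lem}\label{LRob}
Let $F$ be a unital simple AF algebra with a unique tracial state. Let $B$ be a separable simple exact stably
projectionless $\js$-stable \CA. Let $\kappa:K_0(\zo\otimes F)\to K_0(B)$ be a group homomorphism
whose range is annihilated by all traces. Then some embedding $\zo\otimes F\to B$ induces $\kappa$.
\end{lem}

\begin{proof}
The algebra $B$ has stable rank one \cite{FLL}. By \cite[Theorem 6.11]{RS}, the augmented Cuntz semigroup
$\Cu^\sim(B)$ is the disjoint union of $K_0(B)$ and the lower semicontinuous linear
$(-\infty,\infty]$-valued functions on the cone of densely finite traces. Likewise,
$\Cu^\sim(\zo\otimes F)=K_0(\zo\otimes F)\sqcup(-\infty,\infty]$, and here the trace vanishes on $K_0$.
Fix a nonzero positive contraction $b$ in the Pedersen ideal of $B$.
Use $\kappa$ on $K_0$, and send $r\in(-\infty,\infty]$ to the function $\tau\mapsto r\tau(b)$.
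This is a morphism in ${\bf Cu}$, and it sends the class of a strictly positive element below that
of a strictly positive element of $B$. By \cite[Theorem 1.0.1]{Rb}, it is induced by a homomorphism.
This homomorphism is nonzero, hence injective.
\end{proof}

\section{Compression}

We first show that a path of unitaries can be made to use new coordinates as slowly as we like.

\begin{lem}\label{Lslow}
Let $B$ be a \CA, and let $(u_t)_{t\ge0}$ be a norm-continuous path of unitaries in $1+\K\otimes B$ with $u_0=1$.
Let $\delta_0>\delta_1>\cdots$ be positive numbers tending to $0$. Then there are another such path $(v_t)$ with
$\|u_t-v_t\|\to0$, and a continuous function $\ell:(0,\infty)\to[0,\infty)$, such that
\begin{enumerate}
\item[\rm(1)] $\ell(x)=0$ for $x\ge\delta_0$, and $\ell(x)\to\infty$ as $x\to0$;
\item[\rm(2)] $v_{\ell(x)}\in1+M_j(B)$ whenever $x\ge\delta_j$.
\end{enumerate}
\end{lem}

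\begin{proof}
The set $\{u_t-1:t\le T\}$ is compact for each $T$. So there is a continuous family of
positive contractions $q_t\in\K$, lying in a single $M_N$ on each bounded interval, with
\[
\|q_t(u_t-1)q_t-(u_t-1)\|<1/(2+t).
\]
Let $v_t$ be the unitary part of the invertible element $1+q_t(u_t-1)q_t$. Let $T_j$ be the largest $T\le j$ such that
$v_t\in1+M_j(B)$ for all $t\le T$. Then $T_0=0$, and $T_j$ increases to $\infty$.
Put $\ell(\delta_j)=T_j$, interpolate linearly, and let $\ell=0$ on $[\delta_0,\infty)$.
\end{proof}

In the next lemma, a homomorphism $\Lambda$ is given by an infinite matrix of maps over a space $\Omega$.
The $j$-th diagonal entry is a copy of a map $\theta_j$, and it interacts with the other entries only where $f_j=1$.
The element $t_j$ moves this part to a region $V_j$ where the $(0,0)$-entry is already equal to $\theta_j$.

\begin{lem}\label{Lcompress}
Let $\Omega$ be a compact space, and let $R$ be a unital \CA\ with a unital homomorphism $C(\Omega)\to R$, which we
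suppress from the notation. Let $J$ be a countable set with $0\notin J$, and let $\theta_j:C\to A$ $(j\in J)$ be homomorphisms.
Put $D=\diag(0,(\theta_j)_{j\in J})$. Suppose that $\Lambda=D+K$ is a homomorphism, where
\[
K=(K_{il}):C\to\K(\ell^2(\{0\}\cup J))\otimes A\otimes C(\Omega).
\]
Suppose that, for each $j\in J$, we are given $f_j\in C(\Omega,[0,1])$, an open set $V_j\subset\Omega$ and $t_j\in R$
such that, for all $c\in C$,
\begin{enumerate}
\item[\rm(1)] $f_jK_{jl}(c)=K_{jl}(c)$ for all $l\in\{0\}\cup J$;
\item[\rm(2)] $K(c)=e_{00}\otimes\theta_j(c)$ at every point of $V_j$;
\item[\rm(3)] $t_j\in\overline{C_0(V_j)R}$, $\ t_j^*t_j=f_j$, and $t_i^*t_j=0$ for $i\in J\setminus\{j\}$.
\end{enumerate}
Put $t_0=1$. Then
\begin{equation}\label{EPi}
\Pi(c)=\sum_{i,l\in\{0\}\cup J}t_iK_{il}(c)t_l^*
\end{equation}
defines a homomorphism $\Pi:C\to A\otimes R$.
\end{lem}

\begin{proof}
By (3), every finite part of the row $(t_i)$ has norm at most $\sqrt2$. So $\pi(k)=\sum t_ik_{il}t_l^*$
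extends from finite matrices to a bounded $*$-preserving linear map on the compact ones, and $\Pi=\pi\circ K$.
The following computation may be done for finite corners of $K$, and it then passes to the limit.

Let $c,c'\in C$, and write $K,K',D,D'$ for the values at $c$ and $c'$. We have
\[
\Pi(c)\Pi(c')=\sum_{i,l,k,m}t_iK_{il}\,t_l^*t_k\,K'_{km}t_m^*.
\]
By (1) and (3), the terms with $l=k$ add up to $\pi(KK')$, and the terms with distinct $l,k\in J$ vanish.
Let $k\in J$. By (2) and (3), $K_{i0}t_k=0$ for $i\ne0$, and $K_{00}t_k=t_k\theta_k(c)$.
Therefore the terms with $l=0$ and $k\in J$ add up to
\[
\sum_{k\in J}\sum_mt_k\theta_k(c)K'_{km}t_m^*=\pi(DK').
\]
In the same way, the terms with $l\in J$ and $k=0$ add up to $\pi(KD')$.
Since $\Lambda$ and $D$ are multiplicative, $KK'+DK'+KD'=K(cc')$. Thus $\Pi(c)\Pi(c')=\Pi(cc')$.
\end{proof}

\section{Homotopy}

This section proves Theorem \ref{Tcore}, which makes no assumption on the two algebras.

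\begin{df}
Let $\phi,\psi,\theta:C\to A$ be homomorphisms. We write $\phi\sim_\theta\psi$ if there is a norm-continuous
path of unitaries $(u_t)_{t\ge0}$ in $1+\K\otimes A$, with $u_0=1$, such that
\[
\lim_{t\to\infty}\|u_t(\phi\oplus\theta^\infty)(c)u_t^*-(\psi\oplus\theta^\infty)(c)\|=0\quad\text{for all }c\in C.
\]
\end{df}

\begin{thm}\label{Tcore}
Let $C$ and $A$ be \CA s, and let $\phi,\psi:C\to A$ be homomorphisms with $\phi\sim_\phi\psi$ and $\phi\sim_\psi\psi$.
Then $\phi\otimes1\simeq\psi\otimes1$ as homomorphisms from $C$ to $A\otimes\js\otimes\js$.
If $A$ is $\js$-stable, then $\phi\simeq\psi$.
\end{thm}

\begin{proof}
The last assertion follows from the first and \ref{NZ}. Put $\delta_j=2^{-j}/100$ for $j\ge0$.

\medskip\noindent\emph{Step 1: two transitions from $\phi$ to $\psi$.}
Let $\theta$ be $\phi$ or $\psi$. Apply Lemma \ref{Lslow} to a path which implements $\phi\sim_\theta\psi$, and put
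\[
\Lambda^\theta(x)=
\begin{cases}
\psi\oplus\theta^\infty,&x\le0,\\
\Ad(v_{\ell(x)})\circ(\phi\oplus\theta^\infty),&x>0.
\end{cases}
\]
This is a point-norm continuous family of homomorphisms, also at $x=0$. It equals $\phi\oplus\theta^\infty$
for $x\ge\delta_0$. The difference $\Lambda^\theta(x)-0\oplus\theta^\infty$ takes values in $\K\otimes A$.
For $j\ge1$, its $j$-th row vanishes unless $0<x<\delta_j$.

\medskip\noindent\emph{Step 2: a family over the square.}
Let $s\mapsto(p(s),q(s))$, $s\in[0,1]$, run linearly through the points
\[
\left(-\tfrac1{10},-\tfrac1{10}\right),\quad
\left(\tfrac23,-\tfrac1{10}\right),\quad
\left(\tfrac23,\tfrac13\right),\quad
\left(\tfrac{11}{10},\tfrac13\right),\quad
\left(\tfrac{11}{10},-\tfrac1{10}\right)
\]
at the times $s=0,\frac14,\frac12,\frac34,1$. Note that $q(s)\le p(s)$.
Let $\Omega=[0,1]^2$, with points $(s,y)$. Let $J=J^\phi\sqcup J^\psi$ consist of two copies of $\{1,2,\dots\}$, and put
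$\theta_j=\phi$ for $j\in J^\phi$ and $\theta_j=\psi$ for $j\in J^\psi$. Define $\Lambda(s,y)$ as follows.
\begin{itemize}
\item If $y\ge q(s)$, it is $\Lambda^\phi(y-p(s))$ on the coordinates $\{0\}\cup J^\phi$, and $\psi^\infty$ on $J^\psi$.
\item If $y\le p(s)$, it is $\Lambda^\psi(q(s)-y)$ on the coordinates $\{0\}\cup J^\psi$, and $\phi^\infty$ on $J^\phi$.
\end{itemize}
For $q(s)\le y\le p(s)$, both formulas give $\diag(\psi,(\theta_j)_{j\in J})$. So $\Lambda$ is a homomorphism of the form
$D+K$ considered in Lemma \ref{Lcompress}. We have $K=e_{00}\otimes\phi$ on $V^\phi$ and $K=e_{00}\otimes\psi$ on $V^\psi$, where
\begin{align*}
V^\phi&=\{(s,y)\in\Omega: y>p(s)+\delta_0\ \text{ or }\ y<q(s)-\delta_0\},\\
V^\psi&=\{(s,y)\in\Omega:q(s)<y<p(s)\}
\end{align*}
are disjoint open sets. Put $V_j=V^\theta$ for $j\in J^\theta$. Then condition (2) of Lemma \ref{Lcompress} holds.

For $j\in J^\phi$, choose $f_j,f'_j\in C(\Omega,[0,1])$ with $f_j'f_j=f_j$, such that $f_j=1$ where $|y-p(s)|\le\delta_j$,
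and $f'_j=0$ where $|y-p(s)|\ge3\delta_j$. For $j\in J^\psi$, do the same with $q$ in place of $p$.
By Step 1, condition (1) of Lemma \ref{Lcompress} holds.

\medskip\noindent\emph{Step 3: making room.}
Let $R=C([0,1],\js\otimes\js)$. We map $C(\Omega)$ to $R$ by sending $f$ to $s\mapsto f(s,z)\otimes1$, with $z$ as in \ref{NZ}.
Let $g^\theta\in C(\Omega)_+$ be nonzero exactly on $V^\theta$. For $j\in J^\theta$, put $b_j=g^\theta(1\otimes h_j)\in R$.
The elements $b_j$, $j\in J$, are positive and mutually orthogonal.

Put $I^\phi=[0,\frac34]$ and $I^\psi=[\frac14,1]$. For $s\in I^\theta$, the slice $\{y:(s,y)\in V^\theta\}$ has
Lebesgue measure at least $\frac14$. Indeed, the slice of $V^\phi$ contains $(\frac23+\delta_0,1]$ for $s\le\frac12$,
and it contains $[0,\frac13-\delta_0)$ for $\frac12\le s\le\frac34$. The slice of $V^\psi$ contains $(\frac13,\frac23)$ for
$s\ge\frac14$. By \eqref{Eh}, for $j\in J^\theta$ and $s\in I^\theta$,
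\[
d_\tau(f'_j(s))\le6\delta_j\le\tfrac12\cdot\tfrac14\cdot2^{-j-1}\le\tfrac12\,d_\tau(b_j(s)),
\]
where $\tau$ is the trace of $\js\otimes\js$. Every tracial state of $C(I^\theta,\js\otimes\js)$ is an integral
of the traces of the fibres, and $b_j$ is full in this algebra. Lemma \ref{Lcomp} gives an element $t_j$ over $I^\theta$, in the closed
right ideal generated by $b_j$, with $t_j^*t_j=f_j$.

For $j\in J^\phi$ we have $f_j(s,\cdot)=0$ when $s\ge\frac34$, and for $j\in J^\psi$ we have $f_j(s,\cdot)=0$ when $s\le\frac14$.
So $t_j$ extends by zero to an element of $\overline{b_jR}$ with $t_j^*t_j=f_j$. This gives condition (3) of Lemma \ref{Lcompress}.

\medskip\noindent\emph{Step 4.}
Lemma \ref{Lcompress} now yields a homomorphism
\[
\Pi:C\to A\otimes R=C([0,1],A\otimes\js\otimes\js).
\]
The edge $\{0\}\times[0,1]$ lies in $V^\phi$, and the edge $\{1\}\times[0,1]$ lies in $V^\psi$.
By \eqref{EPi}, $\Pi$ equals $\phi\otimes1$ at $s=0$ and $\psi\otimes1$ at $s=1$.
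\end{proof}

\begin{rem}
Both transitions are needed. The first one converts $\phi$ into $\psi$, but only while some of $\phi$ is left to borrow from.
The second one borrows from $\psi$. It is run backwards to restore some of $\phi$, so that the first can finish,
and it is then undone.
\end{rem}

\section{Uniqueness}

\begin{thm}\label{Tunique}
Let $C$ be a separable nuclear \CA, and let $A$ be a $\sigma$-unital $\js$-stable \CA.
Let $\phi,\psi:C\to A$ be homomorphisms.
\begin{enumerate}
\item[\rm(1)] Suppose that $\phi$ and $\psi$ are unitizably full. Then $KK(\phi)=KK(\psi)$ if and only if $\phi\simeq\psi$.
\item[\rm(2)] Suppose that $C$ and $A$ are unital, and that $\phi$ and $\psi$ are unital and full. Then
$KK(\phi)=KK(\psi)$ if and only if $\phi\simeq\Ad(w)\circ\psi$ for some unitary $w\in A$.
\end{enumerate}
\end{thm}

\begin{proof}
Homotopies and inner automorphisms do not change $KK$-classes. So assume that $KK(\phi)=KK(\psi)$.
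For any $\theta:C\to A$, the Cuntz pair $(\phi\oplus\theta^\infty,\psi\oplus\theta^\infty)$ then has class zero.

(1) Let $\theta$ be $\phi$ or $\psi$. By Lemma \ref{Labs}, $\theta^\infty$ is absorbing. Apply Theorem \ref{TDE}(c) with
$\gamma=\theta^\infty$, and renumber the copies of $\theta$. We get $\phi\sim_\theta\psi$. By Theorem \ref{Tcore}, $\phi\simeq\psi$.

(2) If $\theta:C\to A$ is unital and full, then $\theta\oplus0:C\to M_2(A)$ is unitizably full.
So $\theta^\infty\oplus0^\infty$ is absorbing. Apply Theorem \ref{TDE}(c) to the above pair with $\theta=\phi$
and $\gamma=\phi^\infty\oplus0^\infty$. The resulting unitaries commute asymptotically with the common image $P$ of $1_C$.
Cut them down by $P$ and take unitary parts. We obtain a path of unitaries $(u_t)_{t\ge t_0}$ in $1+\K\otimes A$ such that
$\Ad(u_t)\circ(\phi\oplus\phi^\infty)$ converges pointwise to $\psi\oplus\phi^\infty$.

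By \ref{NZ}, there is $w\in U(A)$ with $[w]=-[u_{t_0}]$ in $K_1(A)$. Then $(w\oplus1)u_{t_0}$ can be joined to $1$
by unitaries in $1+\K\otimes A$. Put $\psi'=\Ad(w)\circ\psi$. Following this path by $(w\oplus1)u_t$, we obtain a path
$(v_t)_{t\ge0}$ which implements $\phi\sim_\phi\psi'$.

Next apply Theorem \ref{TDE}(a) with $\gamma=\psi'^\infty\oplus0^\infty$ and $\sigma=\phi^\infty$, and again cut down by
the images of $1_C$. This gives a norm-continuous path of unitaries $w_t$ such that
$\Ad(w_t)\circ(\phi^\infty\oplus\psi'^\infty)$ converges pointwise to $\psi'^\infty$. The unitaries
\[
(1\oplus w_t)(v_t\oplus1)(1\oplus w_t)^*
\]
lie in $1+\K\otimes A$, start at $1$, and implement $\phi\sim_{\psi'}\psi'$. By Theorem \ref{Tcore}, $\phi\simeq\psi'$.
\end{proof}

\begin{cor}\label{CWhite}
Let $A$ and $B$ be separable simple nuclear $\js$-stable \CA s, both unital or both non-unital.
They are homotopy equivalent if and only if there are nonzero homomorphisms $\phi:A\to B$ and $\psi:B\to A$,
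unital in the unital case, whose $KK$-classes are inverse to each other.
\end{cor}

\begin{proof}
Suppose that $\phi$ and $\psi$ are given. The maps $\psi\phi$, $\phi\psi$ and the two identities are full.
By Theorem \ref{Tunique}, $\psi\phi$ and $\phi\psi$ are homotopic to automorphisms.
So $\phi$ has both a left and a right homotopy inverse.

Conversely, the nonzero homomorphisms on a simple \CA\ are isometric, so they are not homotopic to zero.
Also, a homomorphism which is homotopic to a unital one is unital.
Hence a homotopy equivalence and its inverse have the stated properties.
\end{proof}

\begin{exm}\label{EK1}
Let $A$ be $\sigma$-unital, simple and $\js$-stable, and let $u\in1+A$ be a unitary with $[u]=0$ in $K_1(A)$.
If the spectrum of $u$ is not all of $\T$, then $u$ is an exponential. Otherwise $u$ defines a full homomorphism
$C_0(\T\setminus\{1\})\to A$ with class zero. So does $\exp(2\pi ia)$, where $a\in A_+$ has spectrum $[0,1]$.
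By Theorem \ref{Tunique}, these two unitaries are homotopic. This recovers the injectivity of
$U(\tilde A)/U_0(\tilde A)\to K_1(A)$ in \cite[Corollary 3.8]{Lin}.
\end{exm}

\begin{rem}
The hypotheses of Theorem \ref{Tunique} cannot simply be omitted.
Toms \cite{To} constructs a simple unital AH algebra which is not $K_1$-injective. By the argument of
Example \ref{EK1}, part (1) fails for this target, so $\js$-stability matters.
The identity and the zero map on $\W$ have the same class and are not homotopic, so fullness matters.

For the unitary in part (2), let $n\ge2$, $C=M_n$, $A=M_n(C(\T)\otimes\js)$ and $\phi(x)=x\otimes1$.
Let $w\in A$ be a unitary which generates $K_1(A)=\Z$. Homotopic unital maps on $M_n$ are conjugate by a unitary in
$U_0(A)$, and the class of any unitary commuting with $\phi(M_n)$ is divisible by $n$.
So $\phi$ and $\Ad(w)\circ\phi$ are not homotopic.
\end{rem}

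\section{Existence}

Not every $KK$-class into a $\js$-stable algebra comes from a homomorphism. For example, a trace on $C(S^2)$ vanishes on the
Bott element, so no homomorphism $C_0(\R^2)\to\js$ is nonzero on $K_0$. This difficulty disappears for $\zo$, whose trace
vanishes on $K_0$.

\begin{lem}\label{LV}
There are a unital simple infinite-dimensional AF algebra $F$ with a unique tracial state, a unital embedding
$\beta:C(S^2)\to F$, and an embedding $m:\zo\otimes F\otimes\js\to\zo$ with the following property.
For each open disc $U\subset S^2$, the map
\[
\zo\otimes C_0(U)\to\zo,\qquad a\otimes f\mapsto m(a\otimes\beta(f)\otimes1),
\]
is a $KK$-equivalence.
\end{lem}

\begin{proof}
Let $(y_n)$ be a dense sequence in $S^2$. Let $F$ be the inductive limit of matrix algebras over $C(S^2)$, starting with $C(S^2)$,
where the $n$-th connecting map is $f\mapsto\diag(f,f(y_n),\dots,f(y_n))$ with $2^n-1$ point evaluations.
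Then $F$ is simple, has real rank zero and has a unique tracial state \cite{Go}. We have $K_1(F)=0$ and
$K_0(F)=\Z[\frac12]\oplus\Z$, with the strict order from the first coordinate. The Bott element of $C(S^2)$ goes to $(0,1)$.
By \cite{EG}, $F$ is an AF algebra. In particular $F\otimes\js\cong F$.

Let $\beta$ be the inclusion of the first stage. By Lemma \ref{LRob}, there is an embedding $m$ which induces the projection
$\Z[\frac12]\oplus\Z\to\Z$ on $K_0$. The displayed map is then an isomorphism on $K$-theory. Its domain and its target
satisfy the UCT, so it is a $KK$-equivalence.
\end{proof}

\begin{thm}\label{Texist}
Let $C$ be a separable nuclear \CA, and let $A$ be a $\sigma$-unital $\zo$-stable \CA. Suppose that there is a full
homomorphism $\theta:C\to A$. Then $\phi\mapsto KK(\phi)$ is a bijection from the homotopy classes of full homomorphisms
$C\to A$ onto $KK(C,A)$.
\end{thm}

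\begin{proof}
Full maps into $A$ are unitizably full, by \ref{NZ0}. So injectivity is Theorem \ref{Tunique}(1).

For surjectivity, let $F$, $\beta$ and $m$ be as in Lemma \ref{LV}. Put $R=F\otimes\js$, and regard $\beta$ as a map into $R$.
The trace of $R$ induces a probability measure $\mu$ of full support on $S^2=\C\cup\{\infty\}$.
After rescaling the coordinate, we may assume that $\mu(\T)=0$. Let $\D$ be the closed unit disc, $U$ its interior,
and $V=\{y\in S^2:|y|>2\}$. Choose $\frac13>\delta_0>\delta_1>\cdots$ tending to $0$ with
\begin{equation}\label{Emu}
\mu\{y:1-3\delta_j<|y|<1+3\delta_j\}\le2^{-j-2}\mu(V).
\end{equation}
Fix $\kappa\in KK(C,A\otimes C_0(U))$. We will construct a full homomorphism $\Pi:C\to A\otimes R$ with
\begin{equation}\label{Eclass}
KK(\Pi)=KK(\theta\otimes1_R)+(\id_A\otimes\beta)_*\kappa .
\end{equation}

\medskip\noindent\emph{Step 1: moving the class into a thin annulus.}
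Put $\gamma=\theta^\infty$. By Lemma \ref{Labs}, this constant family is absorbing over both $A\otimes C_0(U)$ and $A\otimes C(\D)$.
By Theorem \ref{TDE}(b), $\kappa=[\Phi,\gamma]$, where $\Phi-\gamma$ takes values in $\K\otimes A\otimes C_0(U)$.
Regard $\Phi$ as a family over $\D$ which equals $\gamma$ on $\T$.

Evaluation at a point of $\T$ is a homotopy equivalence $C(\D)\to\C$. So the pair $(\gamma,\Phi)$ has class zero in
$KK(C,A\otimes C(\D))$. Apply Theorem \ref{TDE}(c), and write $\Phi$ again for $\Phi\oplus\gamma$, after renumbering the coordinates.
Then apply Lemma \ref{Lslow}. We obtain unitaries $v_t\in1+\K\otimes A\otimes C(\D)$ and a function $\ell$ as in that lemma, such that
\begin{equation}\label{Econv}
\lim_{t\to\infty}\ \sup_{y\in\D}\|v_t(y)\gamma(c)v_t(y)^*-\Phi(c)(y)\|=0\quad\text{for all }c\in C.
\end{equation}
For $r\in[0,\infty)$ and $y\in S^2$, put
\[
\Lambda^r(y)=
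\begin{cases}
\Ad\big(v_r(y/(1-\delta_0))\big)\circ\gamma,&|y|\le1-\delta_0,\\
\Ad\big(v_{r+\ell(1-|y|)}(y/|y|)\big)\circ\gamma,&1-\delta_0\le|y|<1,\\
\gamma,&|y|\ge1.
\end{cases}
\]
Since $\Phi=\gamma$ on $\T$, \eqref{Econv} shows that this is point-norm continuous in $(r,y)$, also at $|y|=1$.
As $r\to\infty$, it converges uniformly in $y$ to the family which is $\Phi(y/(1-\delta_0))$ for $|y|\le1-\delta_0$ and $\gamma$ elsewhere.
Hence $\Lambda:=\Lambda^0$ satisfies $[\Lambda,\gamma]=\kappa$.

Put $\Delta=\Lambda-\gamma$. Since $v_0=1$, Lemma \ref{Lslow}(2) shows that the $j$-th row and column of $\Delta$ vanish outside
$W_j=\{y:1-\delta_j<|y|<1\}$.

\medskip\noindent\emph{Step 2: compression.}
For $j\ge1$, choose $f_j,f'_j\in C(S^2,[0,1])$ with $f'_jf_j=f_j$, such that $f_j=1$ on $W_j$ and $f'_j$ vanishes outside the set in
\eqref{Emu}. Let $g\in C(S^2)_+$ be nonzero exactly on $V$, and put $b_j=\beta(g)(1\otimes h_j)\in R$ for $j\ge0$.
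By \eqref{Eh} and \eqref{Emu}, $d_\tau(\beta(f'_j))\le\frac12d_\tau(b_j)$.
Lemma \ref{Lcomp} gives $t_j\in\overline{b_jR}$ with $t_j^*t_j=\beta(f_j)$ for $j\ge1$.

Now Lemma \ref{Lcompress} applies with $\Omega=S^2$, $J=\{1,2,\dots\}$, $\theta_j=\theta$, $V_j=V$ and
$K=e_{00}\otimes\theta+\Delta$. With $t_0=1$, it gives a homomorphism
\[
\Pi=\theta\otimes1_R+\sum_{i,l\ge0}t_i\Delta_{il}t_l^*:\ C\to A\otimes R.
\]
We have $t_l^*b_0=0$ for $l\ge1$, and $\Delta_{i0}(c)b_0=0$ for all $i$. So $\Pi(c)(1\otimes b_0)=\theta(c)\otimes b_0$.
Since $R$ is simple and nuclear and $\theta$ is full, $\Pi$ is full.

\medskip\noindent\emph{Step 3: the class of $\Pi$.}
Let $E\subset\K\otimes C_0(U)$ be the hereditary subalgebra of matrices whose $j$-th row and column vanish outside $W_j$ for all $j\ge1$.
The inclusions
\[
e_{00}\otimes C_0(U)\subset E\subset\K\otimes C_0(U)
\]
are inclusions of full hereditary subalgebras, so they are $KK$-equivalences. The elements of $E$ vanish on $V$.
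Therefore $\pi(k)=\sum t_i\beta(k_{il})t_l^*$ is a homomorphism from $E$ to $R$, and its restriction to $e_{00}\otimes C_0(U)$ is $\beta$.

The map $\Delta$ takes values in $A\otimes E$. So $\Lambda$ and $\gamma=\theta\otimes1$ are homomorphisms into $A\otimes E^\dagger$,
and they define a class $\xi\in KK(C,A\otimes E)$. Under the above equivalences, $\xi$ corresponds to $\kappa$.
Finally, $\Pi=(\id_A\otimes\pi^\dagger)\circ\Lambda$ and $\theta\otimes1_R=(\id_A\otimes\pi^\dagger)\circ\gamma$. Thus
\[
KK(\Pi)-KK(\theta\otimes1_R)=(\id_A\otimes\pi)_*\xi=(\id_A\otimes\beta)_*\kappa,
\]
which is \eqref{Eclass}.

\medskip\noindent\emph{Step 4.}
Write $A=A'\otimes\zo$, and let $\bar m=\id_{A'}\otimes m:A\otimes R\to A$. The range of $\bar m$ generates $A$ as an ideal, so
$\bar m\circ\Pi$ is full. By \eqref{Eclass}, its class is a fixed element of $KK(C,A)$ plus
$(\bar m\circ(\id_A\otimes\beta))_*\kappa$. By Lemma \ref{LV}, the second term runs through all of $KK(C,A)$ as $\kappa$ varies.
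\end{proof}

It remains to find one full homomorphism.

\begin{lem}\label{Lembed}
If $C$ is separable and nuclear and has a faithful tracial state, then $C\otimes\zo$ embeds in $\zo$.
\end{lem}

\begin{proof}
The algebra $C\otimes\W$ is nuclear and $KK$-contractible, so it satisfies the UCT. It has a faithful tracial state, which is amenable.
By \cite[Theorem A]{Saf}, it embeds in a unital simple AF algebra $F$ with a unique tracial state.
By \ref{NZ0} and Lemma \ref{LRob}, we have embeddings
\[
C\otimes\zo\cong C\otimes\zo\otimes\zo\to C\otimes\W\otimes\zo\to F\otimes\zo\to\zo.\qedhere
\]
\end{proof}

\begin{cor}
Let $C$ be a separable nuclear \CA\ with a faithful tracial state, and let $A$ be any unital \CA. Then $KK(C,A)$ is in natural bijection with the set of
homotopy classes of full homomorphisms from $C\otimes\zo$ to $A\otimes\zo$.
\end{cor}

\begin{proof}
The composition $C\otimes\zo\to\zo\to1_A\otimes\zo$ is full, and $\zo$ is $KK$-equivalent to $\C$. Apply Theorem \ref{Texist}.
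\end{proof}

\begin{thm}\label{Tclass}
Let $A$ and $B$ be separable simple nuclear stably projectionless $\zo$-stable \CA s. Then $A$ and $B$ are homotopy equivalent
if and only if they are $KK$-equivalent and either both or neither have a tracial state.
In that case, every $KK$-equivalence from $A$ to $B$ is induced by a homotopy equivalence, which is unique up to homotopy.
\end{thm}

\begin{proof}
Suppose that $A$ and $B$ are homotopy equivalent. Then they are $KK$-equivalent. By Corollary \ref{CWhite}, each embeds in the other.
A tracial state on a simple algebra is faithful, so it restricts to a nonzero bounded trace on every nonzero subalgebra.
Hence both or neither have a tracial state.

For the converse, we first show that $A$ embeds in $B$. If $A$ has a tracial state, then Lemmas \ref{Lembed} and \ref{LRob} give embeddings
$A\cong A\otimes\zo\to\zo\to B$.

Suppose that neither algebra has a tracial state. A separable exact $\js$-stable \CA\ with no nonzero unital quotient and no
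nonzero bounded trace is stable \cite[Theorem 3.6]{HRW}. So $A$ and $B$ are stable.
Being stably projectionless, $A$ has a nonzero densely finite trace (see \cite[Theorem 2.3]{Lin}).
Let $A_0$ be the hereditary subalgebra generated by a nonzero positive element of the Pedersen ideal of $A$.
Then $A_0$ has a faithful tracial state, and $A\cong A_0\otimes\K$ by Brown's theorem. The same two lemmas give embeddings
\[
A\cong A_0\otimes\zo\otimes\K\to\zo\otimes\K\to B\otimes\K\cong B.
\]

By symmetry, $B$ also embeds in $A$. Embeddings into a simple algebra are full. Let $\kappa\in KK(A,B)$ be invertible.
By Theorem \ref{Texist}, there are full homomorphisms $\phi:A\to B$ and $\psi:B\to A$ with classes $\kappa$ and $\kappa^{-1}$, and they are unique
up to homotopy. By Theorem \ref{Tunique}(1), $\psi\phi\simeq\id_A$ and $\phi\psi\simeq\id_B$.
\end{proof}

\begin{rem}
If $A$ and $B$ satisfy the UCT, then ``$KK$-equivalent'' in Theorem \ref{Tclass} can be replaced by $K_*(A)\cong K_*(B)$.
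In that case the isomorphism class also depends on the cone of traces and its scale \cite{GL}. The homotopy type
retains from these only whether some nonzero trace is bounded.

Without the UCT, Theorem \ref{Tclass} shows for instance that $A\otimes\W$ is homotopy equivalent to $\W$ for every separable simple nuclear
\CA\ $A$ with a tracial state. Indeed, both algebras are $KK$-contractible and stably projectionless, and both have tracial states. They are $\zo$-stable because
$\W\otimes\zo\cong\W$ by \cite{EGLN}.
\end{rem}

\end{document}
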